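\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bH}{\mathbb H}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\m}{\mathsf m}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
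\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\SO}{\operatorname{SO}}

\begin{document}

\title[Counting and rigidity for non-discrete orbits]
{Counting and rigidity for non-discrete orbits of Kleinian groups of critical exponent greater than one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The group $\SO(3,1)^\circ$ acts on the hyperboloid of one sheet, whose points are the oriented circles in the sphere. Let $\G$ be any discrete subgroup with critical exponent $\delta>1$. We construct an open invariant set of circles, dense among those meeting the limit set, on which Ratner's theorems hold. Every orbit in it is either dense, or discrete with non-elementary stabilizer. The Haar measure is its only non-atomic invariant Radon measure up to scaling, and its discrete orbits become equidistributed. Every dense orbit enters every open subset under at least $T^{\delta-1-o(1)}$ elements of norm at most $T$, and the corresponding circles cut the limit set in dimension at least $\delta-1$.

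Neither the threshold $1$ nor the exponent $\delta-1$ can be improved. No finiteness, topological or arithmetic condition is placed on $\G$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and overview}
Let $Q$ be a real quadratic form of signature $(3,1)$ on $V=\R^4$, with bilinear form $\langle\cdot,\cdot\rangle$. The group $G=\SO(Q)^\circ\cong\PSL_2(\mathbb C)$ acts from the right on
\[
\cC=\{c\in V: Q(c)=1\}\cong \PSL_2(\R)\backslash G
\]
and preserves a Haar measure $\m_0$ there. A point of $\cC$ is an oriented circle in $\partial\bH^3$, or equivalently an oriented geodesic plane in $\bH^3$. For a discrete subgroup $\G<G$, a point $c\in\cC$ and a set $B\subset\cC$, put
\[
N_T(c,B)=\#\{\g\in\G:\ \|\g\|\le T,\ c\g\in B\},
\]
where $\|\g\|$ is the operator norm on $V$. The action of a lattice on $\cC$ is well understood.

\begin{theorem}[Ratner, Shah, Dani, Mozes--Shah \cite{R1,R2,Sh,Da,MS}]\label{lattice}
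Let $\G$ be a lattice in $G$. Every $\G$-orbit in $\cC$ is discrete or dense, and only countably many are discrete. Every $\G$-invariant Radon measure without atoms is a multiple of $\m_0$, and any sequence of distinct discrete orbits becomes equidistributed.
\end{theorem}

For a dense orbit of a lattice, $N_T(c,B)$ grows linearly in $T$ by a theorem of Gorodnik and Weiss \cite{GW}.

For groups of infinite covolume, Oh and Shah \cite{OS} counted the points of $c\G$ under the hypothesis that this orbit is discrete. The study of the remaining orbits was begun by McMullen, Mohammadi and Oh \cite{MMO1,MMO2}. They proved a closed-or-dense theorem for convex cocompact acylindrical groups, which Benoist and Oh \cite{BO} extended to allow cusps; see the survey \cite{Oh}. Miller \cite{Mi} has recently classified the invariant Radon measures for manifolds with Fuchsian ends. In all these settings the topology of the manifold forces each circle separating the limit set to cut it in a set containing a thick Cantor set, which guarantees recurrence. This fails for Schottky groups and quasifuchsian groups, for instance. For such groups Mohammadi and Oh \cite{MO}, and then Maucourant and Schapira \cite{MaS}, showed that the recurrence of \emph{almost every} unipotent orbit depends on whether the critical exponent exceeds $1$.

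We show that this numerical condition alone is enough to control \emph{every} orbit in an open dense set.

\subsection{Statement of main result}
Let $\G<G$ be discrete, with critical exponent $\delta$, limit set $\Lambda$ and radial limit set $\Lambda_{\rm r}$. It may have torsion and need not be finitely generated. A circle missing $\Lambda$ has a discrete orbit, so the dynamics takes place in the closed set
\[
\cC_\Lambda=\{c\in\cC: c\cap\Lambda\ne\emptyset\}.
\]
We call an orbit \emph{dense} if its closure is $\cC_\Lambda$. An orbit $c\G$ in an open invariant set $\cO$ is called \emph{periodic} if it has no accumulation point in $\cO$ and the stabilizer $\G_c$ is non-elementary. Such a stabilizer determines $\pm c$, so there are only countably many periodic orbits.

\begin{theorem}\label{main}
Let $\G<G$ be a discrete subgroup with $\delta>1$. There is an open $\G$-invariant set $\cO\subset\cC$, with closure $\cC_\Lambda$, which has the following properties.
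\begin{enumerate}
\item Every orbit in $\cO$ is periodic or dense. More precisely, a closed invariant set which does not contain $\cC_\Lambda$ meets $\cO$ in finitely many orbits, all periodic.
\item For every non-periodic $c\in\cO$ and every open $B\subset\cC$ meeting $\cC_\Lambda$,
\[
\liminf_{T\to\infty}\frac{\log N_T(c,B)}{\log T}\ge\delta-1
\qquad\text{and}\qquad \dim_{\rm H}(c\cap\Lambda_{\rm r})\ge\delta-1 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
(1) For bounded $B$ one has $\m_0(B\cap B\g)\ll\|\g\|^{-1}$. Hence $\sum_{c\g\in B}\|\g\|^{-t}<\infty$ for almost every $c$ whenever $t>\delta-1$. So both bounds in Theorem \ref{main}(2) are attained almost everywhere in $\cO$, for bounded $B$.

(2) The same estimate shows that almost every orbit is discrete if $\delta<1$. A Fuchsian lattice has $\delta=1$ and has no dense orbit. So the condition $\delta>1$ cannot be weakened.

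(3) Theorem \ref{main}(2) has no matching upper bound in general. If $\G$ contains a cocompact Fuchsian group, every circle tangent to a translate of its limit circle has $N_T(c,B)\gg T^{1/2}$ for a suitable bounded open $B$. These circles are dense in $\cC_\Lambda$. A Baire generic circle therefore has upper exponent at least $1/2$, which exceeds $\delta-1$ when $\delta<3/2$.

(4) The set $\cO$ contains every dense orbit, but we do not have a geometric description of it as in the acylindrical case. It need not contain all circles separating $\Lambda$, because of the wild orbit closures for quasifuchsian groups found in \cite{MMO1}.

(5) The dimension bound is a form of Marstrand's slicing theorem \cite{Ma} with only countably many exceptions in an open set. The theorems of Shmerkin \cite{Shm} and Wu \cite{Wu} on all slices of self-similar sets are upper bounds. The stable intersections of Moreira and Yoccoz \cite{MY} are obtained by perturbing the Cantor sets, whereas $\G$ is fixed here.
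\end{remark}

\subsection{Invariant measures and equidistribution of periodic orbits}
The other assertions of Theorem \ref{lattice} hold on the same set $\cO$.

\begin{theorem}\label{measure}
Let $\delta>1$. Every $\G$-invariant Radon measure on $\cO$ without atoms is a multiple of $\m_0|_\cO$. Hence, up to scaling, the ergodic invariant Radon measures on $\cO$ are $\m_0|_\cO$ and the counting measures of the periodic orbits.
\end{theorem}

\begin{theorem}\label{periodic}
Let $\delta>1$ and let $c_i\G$ be a sequence of distinct periodic orbits in $\cO$.
\begin{enumerate}
\item Suitable multiples of their counting measures converge to $\m_0$ on $C_c(\cO)$.
\item The critical exponents of the stabilizers satisfy $\liminf_i\delta(\G_{c_i})\ge\delta-1$.
\end{enumerate}
\end{theorem}

\subsection{Thin groups and normal subgroups}
The first application is a quantitative statement of Oppenheim type for thin orbits.

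\begin{corollary}\label{thin}
Suppose that $Q$ is rational, $\G\subset\SO_Q(\Z)$ and $\delta>1$. A point $c\in\cO$ is periodic if and only if it is proportional to a rational vector. For every other $c\in\cO$, every $v\in V\setminus\{0\}$ and every non-empty open interval $I$,
\[
\#\{\g\in\G:\ \|\g\|\le T,\ \langle c,v\g\rangle\in I\}\ge T^{\delta-1-o(1)} .
\]
\end{corollary}

The second concerns arbitrary regular covers of finite volume manifolds, including those on which the geodesic flow is dissipative.

\begin{corollary}\label{normal}
Let $\G$ be a non-trivial normal subgroup of a lattice in $G$. Every $\G$-invariant Radon measure on $\cC$ without atoms is a multiple of $\m_0$. The bounds of Theorem \ref{main}(2) hold for all but countably many $c\in\cC$.
\end{corollary}

\subsection{On the proof}
We take a finite set $\cA\subset\G$ generating a free contracting semigroup. For a circle $c$ we follow those translates $cw$, $w\in\cA^k$, which stay in a fixed compact set. The circle is called $k$-resonant if many of them nearly coincide.

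In Sections \ref{sec:dim} and \ref{sec:equi} we prove equidistribution for circles which are not resonant at any large level. We follow the scheme of Lindenstrauss--Mohammadi \cite{LM} and B\'enard--He \cite{BH} in finite volume. A two-point estimate in the spirit of \cite{BQ} gives a small dimension. The multislicing theorem of \cite{BH}, which rests on Bourgain's projection theorem \cite{Bou}, raises it almost to $3$. Two changes are needed here. The spectral gap is replaced by an energy estimate as in \cite{Ma,PS}, which uses $\delta>1$. Also, the number of surviving translates depends on $c$, and we control it by pruning $\cA$.

Resonances are usually handled by a closing lemma, which requires algebraic entries. Instead we show in Section \ref{sec:res} that the elements of $\G$ responsible for a resonance can be used to leave it by a very small move, unless they fix the circle exactly. Making these moves at all levels gives the rigidity theorems (Section \ref{sec:rigid}). Making them at random gives the counting theorem (Section \ref{sec:count}).

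\section{Contracting systems and their slices}\label{sec:sys}

\subsection{Circles}
We identify $V$ with the space of Hermitian forms
\[
v(z)=a_2|z|^2+a_1\bar z+\bar a_1z+a_0,\qquad v=(a_2,a_1,a_0)\in\R\times\mathbb C\times\R,
\]
so that
\[
Q(v)=|a_1|^2-a_0a_2,\qquad (vg)(z)=|g'(z)|^{-1}v(gz).
\]
The circle attached to $c\in\cC$ is its zero set, and the circle $cg$ is $g^{-1}(c)$. We have $|\nabla c|^2=4(1+a_2c)$, so near the circle $|c(z)|$ is comparable to the distance from it. We use the norm $\|v\|^2=a_2^2+2|a_1|^2+a_0^2$. Then $\|g\|=e^{d(o,go)}$ for $o=(0,1)\in\bH^3$, and $\iota(z)=1/z$ acts isometrically. Balls $B(c,r)$ are open balls in $\cC$. We normalize $d\m_0=da_2\,da_0\,d\vartheta$, where $d\vartheta$ is the uniform probability measure for $\vartheta=\arg a_1$.

Let $D_r=\{|z|\le r\}$. Let $\Omega\subset\cC$ be the compact set of circles meeting both $D_{1/2}$ and $\iota(D_{1/2})$. Let $\Omega^\circ\subset\Omega$ be the open set of circles meeting the interiors of both $D_{1/3}$ and $\iota(D_{1/3})$. Both sets are $\iota$-invariant. The letter $C$ denotes an absolute constant, which may change from line to line.

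\subsection{Systems}
Every $g\in G$ with $g(0)\ne\infty$ has the form
\[
g=[x_g,\rho_g,y_g]:\ z\mapsto x_g+\frac{\rho_gz}{1-y_gz}.
\]
Put $g^\vee=\iota g^{-1}\iota=[y_g,\rho_g,x_g]$. Then $(gh)^\vee=h^\vee g^\vee$ and
\begin{equation}\label{rho}
\rho_{gh}=\rho_g\rho_h(1-y_gx_h)^{-2}.
\end{equation}

\begin{definition}
A \emph{system} of ratio $\la$ and dimension $s$ is a set $\cA\subset\G$ with $\la^{-s}$ elements such that, for distinct $g,h\in\cA$,
\begin{enumerate}
\item[(S1)] $g(D_{1/5})\cup g^\vee(D_{1/5})\subset D_{1/5}$;
\item[(S2)] $\la/2\le|\rho_g|\le\la$;
\item[(S3)] $|x_g-x_h|\ge100\la$ and $|y_g-y_h|\ge100\la$.
\end{enumerate}
We always assume that $\la$ is below a small absolute constant. The \emph{dual} $\cA^\vee$ is a system in $\iota\G\iota$.
\end{definition}

The following is a variant of the construction of Bishop and Jones \cite{BJ}.

\begin{lemma}\label{exist}
{\rm(1)} There is $\e_\G>0$ such that every finite $S\subset\G$ satisfying {\rm(S1)} and {\rm(S2)} contains a system with at least $\e_\G\#S$ elements.

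{\rm(2)} If $1<s_1<\delta$, then some conjugate of $\G$ contains systems of dimension at least $s_1$ and arbitrarily small ratio.
\end{lemma}

\begin{proof}
If $g,h\in S$ violate (S3), then $g^{-1}h$ or $gh^{-1}$ lies in a fixed compact set. So (1) follows from discreteness.

Let $s_1<s_2<\delta$. By compactness there are $\xi,\xi'\in\partial\bH^3$ such that $\sum\|\g\|^{-s_2}$ diverges when $(\g o,\g^{-1}o)$ is restricted to any neighborhood of $(\xi,\xi')$. The pair $(\g_0\xi,\xi')$ has the same property for all $\g_0\in\G$. As $\G$ is non-elementary we may assume $\xi\ne\xi'$, and after conjugation $(\xi,\xi')=(0,\infty)$. Then $\sum|\rho_\g|^{s_2}$ diverges over the $\g$ with $|x_\g|,|y_\g|,|\rho_\g|\le1/10$, and these satisfy (S1). Sort them by the dyadic size of $|\rho_\g|$ and apply (1).
\end{proof}

We identify a word $w\in\cA^k$ with the product of its letters. By (S1) we have $|x_w|,|y_w|\le1/5$. Hence, by \eqref{rho},
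\begin{equation}\label{size}
(\la/4)^k\le|\rho_w|\le(2\la)^k,\qquad \|w^{\pm1}\|\asymp|\rho_w|^{-1},\qquad \|w^{\pm1}\|\le\la^{-2k},
\end{equation}
and $w$ multiplies distances in $D_2$ by factors between $|\rho_w|/2$ and $3|\rho_w|$. In particular $w(D_2)\subset D_{1/4}$ if $k\ge1$. Looking at the first letter where two words differ, we get from (S3) that
\begin{equation}\label{sep}
\dist(u(D_2),u'(D_2))\ge(\la/4)^j\qquad\text{for distinct }u,u'\in\cA^j .
\end{equation}

\subsection{Slices}
For a circle $c$, let
\[
W_k(c)=\{w\in\cA^k: c\text{ meets }w(D_{1/2})\},\qquad W_k(B)=\bigcup_{c\in B}W_k(c).
\]
Call $c$ \emph{large} if its Euclidean diameter is at least $1$. All circles in $\Omega$ are large. For large $c$ and $k\ge1$, we have $w\in W_k(c)$ if and only if $cw\in\Omega$. Moreover $uw\in W_{j+k}(c)$ if and only if $u\in W_j(c)$ and $w\in W_k(cu)$.

\begin{definition}
The system $\cA$ is \emph{$\beta$-thin} if $\#W_1(c)\le\la^{-\beta}$ for every large circle $c$, and the same holds for $\cA^\vee$.
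\end{definition}

By (S3), every system is $1$-thin and has $s\le2$. In the next two lemmas $\cA$ is $\beta$-thin, $B\subset\Omega$ has diameter at most $\la^{3k/2}$, $c_0\in B$ and $0\le j\le k$.

\begin{lemma}\label{count}
The circle $c_0$ meets $w(D_1)$ for every $w\in W_k(B)$. At most $2\la^{-\beta(k-j)}$ words of $W_k(B)$ have a given prefix of length $j$. At most $2\la^{-\beta(k-j)}$ words $w\in\cA^k$ with $Bw^{-1}\cap\Omega\ne\emptyset$ have a given suffix of length $j$.
\end{lemma}

\begin{proof}
Let $w\in W_k(B)$. At some point of the disc $w(D_{1/2})$ we have $|c_0|<r$, where $r=C\la^{3k/2}$ is much smaller than $|\rho_w|$. As $|\nabla c_0|$ is close to $2$ there, $c_0$ vanishes somewhere in $w(D_1)$, and $|c_0|>r$ somewhere in $w(D_{1/2})$. So $w(D_{1/2})$ meets one of the two large circles $\{c_0=\pm r\}$, and thinness gives the second claim. The third is the second for $\cA^\vee$, because $cw^{-1}\iota=(c\iota)w^\vee$.
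\end{proof}

Call $v\in V$ \emph{almost tangent} at $c_0$ if $|\langle v,c_0\rangle|\le\e_0\|v\|$, for a small absolute constant $\e_0$. If $c_1,c_2\in\cC$ are close to $c_0$, this applies to $c_1-c_2$ and to all vectors in $c_1^\perp$. Let $\mathrm{Pol}\cong\R^3$ be the space of real polynomials of degree at most $2$.

\begin{lemma}\label{chart}
There are a linear map $\Pi:V\to\mathrm{Pol}$ and numbers $t_w\in[-C,C]$, for $w\in W_k(B)$, such that:
\begin{enumerate}
\item $\|\Pi v\|\asymp\|v\|$ if $v$ is almost tangent at $c_0$;
\item $p=\Pi v$ satisfies $|p(t_w)|\le C|\rho_w|\,\|vw\|$ and $|p'(t_w)|\le C\|vw\|$;
\item $|t_w-t_{w'}|\ge(\la/4)^j/C$ if $w,w'$ have different prefixes of length $j$;
\item for $0\ne p\in\mathrm{Pol}$, at most $C4^j\la^{-\beta(k-j)}$ words satisfy $|p(t_w)|\le\la^{2j}\|p\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $h$ in a fixed compact subset of $G$ which maps $\R\cup\{\infty\}$ onto $c_0$, with $|h(\infty)|\ge2$. Put $\Pi v=(vh)|_\R$. The kernel of $\Pi$ is $\R c_0$, which gives (1). By Lemma \ref{count} we can choose $t_w$ with $h(t_w)\in w(D_1)$. Then (2) follows from $v(wz)=|w'(z)|(vw)(z)$, and (3) follows from \eqref{sep}. The set of $t\in[-C,C]$ with $|p(t)|\le r^2\|p\|$ lies in two intervals of length $Cr$. So (4) follows from (3) and Lemma \ref{count}.
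\end{proof}

\section{On the neighborhoods of resonant circles}\label{sec:res}

From now on $\delta>1$. Fix $s_0\in(1,\delta)$ and $\theta\in(0,1/200]$. Put $\beta_0=s_0-1$ and $K=\lceil100/\beta_0\rceil$. In this section and the next, $\cA$ is a $\beta$-thin system with $\beta_0\le\beta\le2$. The phrase ``$k$ is large'' allows dependence on $\cA$.

\begin{definition}
A circle $c\in\Omega$ is \emph{$k$-resonant} if there is $S\subset W_k(c)$ with
\[
\#S\ge\la^{-(1-\theta)\beta k}\qquad\text{and}\qquad\diam(cS)\le\la^{Kk}.
\]
We call $S$ a \emph{resonant set} for $c$. Let $R_k\subset\cC$ be the open $\la^{Kk}$-neighborhood of the set of $k$-resonant circles.
\end{definition}

\begin{proposition}\label{islands}
For large $k$, the set $R_k$ is covered by at most $\la^{-13k}$ disjoint open sets of diameter at most $\la^{Kk/2}$, called the \emph{islands} of level $k$. There is a finite set $F_k$ of circles with non-elementary stabilizers in $\G$, such that each island $Y$ has the following properties.
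\begin{enumerate}
\item For each $c'\in R_k\cap Y$ there is a resonant set $S$ with $c'ww'^{-1}\in Y$ for all $w,w'\in S$.
\item If $\m$ is a $\G$-invariant measure without atoms and $\m(Y)<\infty$, then
\[
\m(R_k\cap Y)\le\la^{\beta k/100}\,\m(Y).
\]
\item Every $\G$-orbit meeting $Y$ meets $Y\setminus R_k$ or $F_k$.
\end{enumerate}
\end{proposition}

\subsection{Transverse words}
Call $\cT\subset\cA^k$ \emph{transverse} if its words have distinct prefixes and distinct suffixes of length $j=\lfloor k/10\rfloor$. Let $S$ be a resonant set for $c$. Apply Lemma \ref{count} to $\{c\}$ and to $cS$. It shows that the number of words of $S$ sharing such a prefix or suffix with a given word is at most
\begin{equation}\label{few}
4\la^{-\beta(k-j)}\le\la^{0.09\beta k}\,\#S .
\end{equation}

\begin{lemma}\label{two}
Let $k$ be large, $\cT\subset S$ transverse and $w_0\in\cT$.
\begin{enumerate}
\item If $v$ is almost tangent at $c$, then $\|vw\|\ge4\|v\|$ for all but at most two $w\in\cT$. If $v$ is almost tangent at $cw_0$, then $\|vw^{-1}\|\ge4\|v\|$ for all but at most two $w\in\cT$.
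\item Suppose that $\#\cT=5$, that $c_1,c_2\in\cC$ are within $\la^{4k}$ of $c$, and that $v=c_1-c_2$ or $v\in c_1^\perp$. Then $\|v\|\le\la^{-2k}\diam(v\cT)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p=\Pi v$. By Lemma \ref{chart}(3) and Lagrange interpolation, among any three words of $\cT$ one has $|p(t_w)|\ge(\la/4)^{2j}\|p\|/C$. For this word,
\[
\|vw\|\ge(2\la)^{-k}(\la/4)^{2j}\|v\|/C\ge4\|v\|.
\]
The second half of (1) is the same argument for $\cA^\vee$ and the set $cS\iota$.

For (2), put $v'=vw_0$ and $r=\diam(v\cT)$. By \eqref{size}, $v'$ is almost tangent at $cw_0$. So (1) gives $w\in\cT$ with
\[
4\|v\|\le\|vw\|\le\|v'\|+r,\qquad4\|v'\|\le\|v'w^{-1}\|\le\|v\|+\la^{-2k}r .
\]
Hence $15\|v\|\le(\la^{-2k}+4)r$.
\end{proof}

\subsection{Proof of Proposition \ref{islands}}
Choose a maximal $3\la^{(K-2)k}$-separated set of $k$-resonant circles. Call them \emph{centers}, and fix a resonant set for each.

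Let $B\subset\Omega$ have diameter at most $\la^{4k}$. By Lemma \ref{two}(2), the resonant sets of two centers in $B$ have no transverse $5$-tuple in common. By \eqref{few}, at least half of the $5$-tuples in a resonant set are transverse. Since $\#W_k(B)\le2\la^{-\beta k}$, the number of centers in $B$ is at most
\[
64\la^{-5\theta\beta k}\le X:=64\la^{-\beta k/40}.
\]
As $\Omega$ has dimension $3$, there are at most $\la^{-13k}$ centers in all.

Put $r_0=\la^{(K-3)k}$, $r_1=\la^{(K-10)k}$ and $r_2=\la^{(K-20)k}$. The balls of radius $r_0$ about the centers cover $R_k$. Join two centers if their balls of radius $r_2$ intersect. An island is the union of these balls over a connected component of the resulting graph. A connected set of $\lfloor X\rfloor+1$ centers would have diameter less than $\la^{4k}$, which is impossible. So an island has at most $X$ centers, and diameter at most $2Xr_2\le\la^{Kk/2}$.

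Fix a center $c$ of $Y$, with resonant set $S$, and put $B_0=B(c,r_0)$. For $h=ww'^{-1}$ with $w,w'\in S$, we have $\|h\|\le\la^{-4k}$ and $\|ch-c\|\le r_0$. Therefore
\begin{equation}\label{move}
B(c,r)h\subset B(c,\la^{-5k}r)\qquad(r\ge r_0).
\end{equation}
This proves (1). By \eqref{few}, $S$ contains a transverse set $\cT$ with $M\ge\la^{-0.09\beta k}$ elements. Fix $w_0\in\cT$.

\subsubsection*{Proof of (2)}
Let $B_1=\bigcup_{w\in\cT}B_0w$. By \eqref{move}, $B_1w_0^{-1}\subset Y$, so $\m(B_1)\le\m(Y)$. Consider the triples $(c_1,c_2,w)\in B_0\times B_0\times\cT$ with $c_1\ne c_2$. Since $\m$ has no atoms, their total mass is $M\m(B_0)^2$.

By Lemma \ref{two}(1), the triples with $\|c_1w-c_2w\|\le\|c_1-c_2\|$ have mass at most $2\m(B_0)^2$. For the others, $w^{-1}$ contracts the pair $(c_1w,c_2w)\in B_1\times B_1$. By the same lemma and the invariance of $\m$, they have mass at most $2\m(B_1)^2$. Thus $\m(B_0)\le2M^{-1/2}\m(Y)$. Summing over the centers of $Y$ proves (2), because $2XM^{-1/2}\le128\la^{\beta k/50}$.

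\subsubsection*{Proof of (3)}
We may assume that the orbit contains a point $c'\in B_0$. Let $\G'$ be generated by the elements $ww'^{-1}$ with $w,w'\in\cT$.

Suppose first that $c'\G'\not\subset B(c,r_1)$. Apply generators one at a time until the ball is left. By \eqref{move} this gives $c_1\in c'\G'$ with $r_1\le\|c_1-c\|<\la^{-5k}r_1$. The $M$ points $c_1ww_0^{-1}$, $w\in\cT$, lie in $B(c,r_2)\subset Y$. If five of them were in one ball of radius $r_0$, Lemma \ref{two}(2) would give $\|c_1-c\|\le3\la^{(K-7)k}<r_1$. Since $M>4X$, one of these points lies outside $R_k$.

Suppose now that $c'\G'\subset B(c,r_1)$. By Lemma \ref{two}(1), the distance between any two points of $c'\G'$ is multiplied by at least $16$ by some generator. Hence $c'\G'=\{c'\}$. By Lemma \ref{two}(2) there is at most one such point in $B_0$, and we put it in $F_k$.

It remains to see that $\G'$ is non-elementary in this case. An elementary discrete subgroup of $G_{c'}\cong\SO(2,1)^\circ$ preserves a pair $\pm v$ with $0\ne v\in c'^\perp$. Then $vw$ would take the same value on five words of $\cT$, contradicting Lemma \ref{two}(2). \qed

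\section{Growth of dimension and existence of thin systems}\label{sec:dim}

For $c\in\Omega$ define a measure on $\Omega$ by
\[
\sigma_n=\sigma_n^c=\la^{\beta n}\sum_{w\in W_n(c)}\delta_{cw}.
\]
Then $\sigma_{n+m}$ is the image of $\sigma_n$ under the operation
\begin{equation}\label{transfer}
\sigma\mapsto\la^{\beta m}\sum_{w\in\cA^m}(\sigma w)|_\Omega ,
\end{equation}
where $\sigma w$ is the push-forward. By thinness this operation does not increase the total mass $|\sigma|$. In particular $|\sigma_n|\le1$.

\begin{proposition}\label{flat}
Given $\kappa\in(0,1)$, there are an integer $L\ge K$ and $\eta,\la_0>0$, depending only on $s_0,\theta,\kappa$, with the following property. Suppose that $\la\le\la_0$, that $k$ is large, that $c\in\Omega$ is not $k$-resonant, and that $Lk\le n\le4Lk$. Let $j=\lceil k/L\rceil$. If $E$ is covered by $\la^{-(3-\kappa)j}$ balls of radius $\la^j$, then $\sigma_n^c(E)\le\la^{\eta k}$.
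\end{proposition}

\subsection{Initial dimension}
Let $I_n(j)$ be the $\sigma_n\otimes\sigma_n$-measure of the set of pairs at distance at most $\la^j$. Put $\alpha_0=\beta_0/12$.

\begin{lemma}\label{initial}
If $c$ is not $k$-resonant, $n\ge7Kk$ and $j\le\theta k$, then $I_n(j)\le C^n\la^{3\alpha_0j-4}$.
\end{lemma}

\begin{proof}
Let $1\le m\le6$ and $j\ge9$, and partition $V$ into cubes $q$ of diameter $\la^j$. Then $I_{n+m}(j)\le C\sum_q\sigma_{n+m}(q)^2$. By Lemma \ref{count}, at most $2\la^{-\beta m}$ words contribute to $\sigma_{n+m}(q)$ in \eqref{transfer}. The Cauchy--Schwarz inequality gives
\[
I_{n+m}(j)\le C\la^{\beta m}\iint\#\{w\in W_m(c_1):\|(c_1-c_2)w\|\le\la^j\}\,d\sigma_n(c_1)\,d\sigma_n(c_2).
\]
Only pairs with $\|c_1-c_2\|\le\la^{j-7}$ contribute. In particular
\begin{equation}\label{crude}
I_{n+m}(j)\le CI_n(j-7).
\end{equation}

Now let $m=6$ and $\la^{j+1}\le\|c_1-c_2\|\le\la^{j-7}$. Apply Lemma \ref{chart} at $c_1$ to $p=\Pi(c_1-c_2)$. Each word counted satisfies $|p(t_w)|\le C\la^5\|p\|\le\la^4\|p\|$, so there are at most $C\la^{-4\beta}$ of them. Hence
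\[
I_{n+6}(j)\le C\bigl(I_n(j+1)+\la^{24\alpha_0}I_n(j-7)\bigr)\qquad(j\ge9).
\]
As $c$ is not $k$-resonant, $I_k(j)\le\la^{\theta\beta_0k}$ for $j>Kk$. Also $I_n(j)\le1$ always. Induction on $l$ now gives, for all $j\in\Z$,
\[
I_{k+6l}(j)\le C^l\bigl(\la^{\theta\beta_0k}+\la^{3\alpha_0(j-J_l)}\bigr),\qquad J_l=\max(Kk+1-l,\,9).
\]
Take $l=\lfloor(n-k)/6\rfloor$, so that $J_l=9$, and use \eqref{crude} for the remaining steps.
\end{proof}

\subsection{Multislicing}
We use the case of linear maps of the following theorem, which is stated in dimension three in \cite[Theorem 4.3]{BHZ}.

\begin{theorem}[B\'enard--He {\cite[Corollary 2.2]{BH}}]\label{BH}
Given $\kappa>0$, there is $\e_1>0$ such that the following holds for all small $\Delta>0$. Let $\alpha\in[\kappa,3-\kappa]$, let $\tau$ be a probability measure on the unit ball of $\R^3$, and let $\varphi$ be a random linear automorphism of $\R^3$ with $\|\varphi^{\pm1}\|\le\Delta^{-\e_1}$. Assume that for all $r\in[\Delta,\Delta^{\e_1}]$:
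\begin{enumerate}
\item every ball of radius $r$ has $\tau$-measure at most $r^\alpha$;
\item for $i=1,2$ and every subspace $W$ of dimension $3-i$, the angle between $W$ and $\varphi^{-1}\operatorname{span}(e_1,\dots,e_i)$ is at most $r$ with probability at most $r^\kappa$.
\end{enumerate}
Then, with probability at least $1-\Delta^{\e_1}$, there is a set $A$ with $\tau(A)\ge1-\Delta^{\e_1}$ such that
\[
\tau(A\cap\varphi^{-1}R)\le\Delta^{\alpha/2+\e_1}
\]
for every translate $R$ of $[0,1]\times[0,\Delta^{1/2}]\times[0,\Delta]$.
\end{theorem}

We need a version for measures of arbitrarily small mass. For $t\in\R$ let
\[
\mathcal R_t=\{p\in\mathrm{Pol}:\ |p''|\le1,\ |p'(t)|\le\Delta^{1/2},\ |p(t)|\le\Delta\}.
\]

\begin{lemma}\label{slice}
Given $\kappa'\in(0,1/2]$, there is $\e_2>0$ such that the following holds for small $\Delta$ and all $\alpha\in[\kappa',3-\kappa']$. Let $\tau$ be a non-zero finitely supported measure on the ball of radius $1/2$ in $\mathrm{Pol}$. Let $\xi$ be a finitely supported measure of mass at most $2$ on $[-C,C]$. Assume that for all $r\ge\Delta$, balls of radius $r$ have $\tau$-measure at most $\Delta^{-\e_2}r^\alpha$, and
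\[
\xi\{t:|p(t)|\le r\|p\|\}\le\Delta^{-\e_2}r^{\kappa'}\qquad(0\ne p\in\mathrm{Pol}).
\]
Then there are measures $\tau_t\le\tau$ such that
\[
\int|\tau-\tau_t|\,d\xi(t)\le\Delta^{\e_2}|\tau|\qquad\text{and}\qquad\sup_p\tau_t(p+\mathcal R_t)\le\Delta^{\alpha/2+\e_2}.
\]
\end{lemma}

\begin{proof}
Add up $N=\lceil1/|\tau|\rceil$ translates of $\tau$, by independent vectors uniformly distributed in the ball of radius $1/2$. Divide by $N|\tau|$ to obtain a probability measure $\bar\tau$. The $\bar\tau$-mass of a dyadic cube of side $r\in[\Delta,1]$ is a sum of independent terms bounded by $b=C\Delta^{-\e_2}r^\alpha$, and its mean is at most $Cr^3\le b$. By the exponential Markov inequality it exceeds $\Delta^{-\e_2}b$ with probability $O(\exp(-\Delta^{-\e_2}))$. There are $O(\Delta^{-3})$ such cubes. So we can fix the translates in such a way that balls of radius $r\ge\Delta$ have $\bar\tau$-measure at most $\Delta^{-3\e_2}r^\alpha$.

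Complete $\xi/2$ to a probability measure by adding a multiple of Lebesgue measure on $[0,1]$. For $t$ with this law let $\varphi(p)=(p'',p'(t),p(t))$. The two subspaces in Theorem \ref{BH}(2) are the line spanned by $(\cdot-t)^2$ and the plane $\{p(t)=0\}$. In each case the angle with $W$ is comparable to $|p_W(t)|$ for some $p_W\in\mathrm{Pol}$ of norm one.

Let $\e_1\le1$ correspond to $\kappa'/2$, and put $\e_2=\kappa'\e_1^2/20$. Theorem \ref{BH} applies to $\bar\tau$ with exponent $\alpha-3\e_2/\e_1$. For an exceptional $t$ put $\tau_t=0$. For any other $t$, one of the $N$ translates gives mass at most $\Delta^{\e_1}|\tau|$ to the complement of $A$. Restrict it to $A$ and translate it back to get $\tau_t$. Since $N|\tau|\le2\Delta^{-\e_2}$, both bounds follow.
\end{proof}

\subsection{Proof of Proposition \ref{flat}}
Say that $(n,j)$ is \emph{$(\alpha,\eta)$-flat} if $\sigma_n=\sigma'+\sigma''$, where $|\sigma''|\le\la^{\eta j}$ and every ball of radius $\la^j$ has $\sigma'$-measure at most $\la^{\alpha j}$. Let $\kappa'=\min(\alpha_0,\kappa/2)$, let $\e_2$ be given by Lemma \ref{slice}, and put $\e_3=\e_2/5$.

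\begin{lemma}\label{increment}
Let $\la$ be small in terms of $\kappa'$, let $\alpha\in[\kappa',3-\kappa']$, let $j$ be large and $m=\lfloor j/4\rfloor$. If $(n,j')$ is $(\alpha,\eta)$-flat whenever $|j'-j|\le m$, then $(n+m,j)$ is $(\alpha+\e_3,\min(\eta/2,\e_3))$-flat.
\end{lemma}

\begin{proof}
Let $\sigma'$ be the minimum of the $2m+1$ measures given by the hypothesis. Then $|\sigma_n-\sigma'|\le(2m+1)\la^{3\eta j/4}$. Put $\Delta=\la^{2m}$ and $r=\la^{j-m}\le\la^{3m}$. Partition $\Omega$ into its intersections $q$ with the cubes of a grid of diameter $r$.

Apply Lemma \ref{chart} to each $q$, with words of length $m$ and a point $c_0\in q$. Let $\tau$ be the image of $r^{-\alpha}\sigma'|_q$ under the injective map $c'\mapsto\Pi(c'-c_0)/(Cr)$, and let
\[
\xi=\la^{\beta m}\sum_{w\in W_m(q)}\delta_{t_w}.
\]
By Lemma \ref{chart}(1) and (4), the two hypotheses of Lemma \ref{slice} hold with constants $C\la^{-3}$ and $C4^m\la^{-2}$. Both are at most $\Delta^{-\e_2}$. Pulling back $r^\alpha\tau_{t_w}$ gives measures $\sigma_{q,w}\le\sigma'|_q$. Put
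\[
\tilde\sigma=\la^{\beta m}\sum_q\sum_{w\in W_m(q)}(\sigma_{q,w}w)|_\Omega\le\sigma_{n+m}.
\]
Then $|\sigma_{n+m}-\tilde\sigma|\le(2m+1)\la^{3\eta j/4}+\Delta^{\e_2}$.

Let $B$ be a ball of radius $\la^j$. By Lemma \ref{count}, at most $2\la^{-\beta m}$ words $w$ contribute to $\tilde\sigma(B)$. Each set $Bw^{-1}$ has diameter at most $C4^mr$, so it meets at most $C^m$ cells $q$. By Lemma \ref{chart}(2), the image of $q\cap Bw^{-1}$ in $\mathrm{Pol}$ is covered by $C^m$ translates of $\mathcal R_{t_w}$. Therefore
\[
\tilde\sigma(B)\le C^mr^\alpha\Delta^{\alpha/2+\e_2}=C^m\la^{\alpha j+2\e_2m}\le\la^{(\alpha+\e_3)j}.\qedhere
\]
\end{proof}

Let $l=\lceil3/\e_3\rceil$, and take an integer $L\ge\max(7K+l,\,2^{l+1}/\theta)$. We claim that for $0\le i\le l$ the pairs $(n,j)$ with
\[
(7K+i)k\le n\le4Lk,\qquad2^{i-l}k/L\le j\le2^{-i}\theta k
\]
are $(\alpha_i,\eta_i)$-flat. Here $\alpha_i=\min(\alpha_0+i\e_3,\,3-\kappa/2)$, and $\eta_i>0$ depends only on $s_0,\kappa,i$.

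For $i=0$, let $\sigma''$ be the restriction of $\sigma_n$ to the points whose $2\la^j$-ball has mass greater than $\la^{\alpha_0j}$. By Lemma \ref{initial},
\[
|\sigma''|\le\la^{-\alpha_0j}I_n(j-1)\le C^n\la^{2\alpha_0j-5}.
\]
The ratio $n/j$ is bounded in terms of $l$ and $L$, so this is at most $\la^{\alpha_0j}$ if $\la_0$ is small and $k$ is large. Lemma \ref{increment} gives the inductive step.

The case $i=l$, $j=\lceil k/L\rceil$ yields $\sigma_n(E)\le\la^{\kappa j/2}+\la^{\eta_lj}$. \qed

\subsection{Pruning}

\begin{proposition}\label{prune}
For every $\e\in(0,1)$, some conjugate of $\G$ contains systems of arbitrarily small ratio which have dimension $s\ge s_0$ and are $(s-1+\e)$-thin.
\end{proposition}

\begin{proof}
Let $\cA$ be a system of small ratio and dimension $s\ge s_0$. Let $\beta\le1$ be the least number for which it is $\beta$-thin, and suppose that $\beta>s-1+\e$. We construct a system with a smaller $\beta$. Apply Proposition \ref{flat} with $\kappa=\e/5$. For large $k$ put $n=Lk$, $j=\lceil k/L\rceil$, $m=\lfloor j/2\rfloor$ and $N=n+m+1$. Let
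\[
E=\{c'\in\Omega:\#W_m(c')>\la^{-(\beta-\e/2)m}\}.
\]
If $c''$ is within $\la^j$ of $c'\in E$, then $|c''(x_w)|\le C(2\la)^m$ for all $w\in W_m(c')$. For a fixed $w$, the circles near $\Omega$ satisfying this inequality have measure at most $C(2\la)^m$. So the $\la^j$-neighborhood of $E$ has measure at most
\[
C\la^{-sm}(2\la)^m\la^{(\beta-\e/2)m}\le C2^m\la^{\e m/2}.
\]
Thus Proposition \ref{flat} applies to $E$. For every $c\in\Omega$ which is not $k$-resonant we get
\begin{equation}\label{gain}
|\sigma^c_{N-1}|\le\la^{\eta k}+\la^{\e m/2}\le\la^{2\eta'N},
\end{equation}
where $\eta'>0$ depends only on $s_0,\theta,\e$.

Delete from $\cA^N$ every word $gw$ with $g\in\cA$ and $w\in W_{N-1}(R_k\cap\Omega)$. Make the corresponding deletion for $\cA^\vee$. Put $l=\lfloor Kk/4\rfloor\le N-1$. Since $\cA$ is $1$-thin, Lemma \ref{count} gives $\#W_l(Y\cap\Omega)\le2\la^{-l}$ for each island $Y$. The proportion of deleted words is therefore at most $4\la^{-13k+(s-1)l}$, which is less than $1/2$.

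If $c_1$ is a large circle and $gw\in W_N(c_1)$ has not been deleted, then $c_1g$ is not $k$-resonant. By \eqref{gain}, at most $\la^{-(\beta-2\eta')N}$ words of $W_N(c_1)$ remain. The same holds for the dual.

Sort the remaining words into $O(N)$ dyadic classes according to $|\rho_w|$, and apply Lemma \ref{exist}(1) to the largest class. By \eqref{size}, the resulting system has ratio $\la'$ with $\log\la'=N\log\la+O(N)$. For large $k$ it has dimension at least $s-C/|\log\la|$, and it is $(\beta-\eta')$-thin.

This step can be repeated at most $1/\eta'$ times. Start from a system of dimension at least $s_1>s_0$ given by Lemma \ref{exist}(2). If its ratio is small enough, the dimension stays above $s_0$ throughout.
\end{proof}

\section{Equidistribution for non-resonant circles}\label{sec:equi}

\subsection{Statement}
Put $\kappa_0=\beta_0/4$, and let $L,\eta,\la_0$ be given by Proposition \ref{flat} for $\kappa=\kappa_0/40$. Let $\e>0$ be sufficiently small in terms of $s_0,\theta,L,\eta$. By Proposition \ref{prune}, after conjugating $\G$ we can fix a $\beta$-thin system $\cA$ with
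\[
s\ge s_0,\qquad\beta=s-1+\e,\qquad\la\le\la_0,\qquad\la^\e\le1/4 .
\]
Implied constants may now depend on $\cA$ and on the test function $f\in C_c^\infty(\Omega^\circ)$. For $\omega\in C(D_{1/5})$ put
\[
\cL_N^\omega f(c)=\E_{w\in\cA^N}\,\omega(x_w)|\rho_w|^{-1}f(cw),\qquad\cL_N=\cL_N^1,
\]
where $\E$ is the uniform average. Let $\nu$ and $\nu^\vee$ be the limiting laws of $x_w$ and $y_w$ as $N\to\infty$. With $n_x=[x,1,0]$ and $\bar n_y=[0,1,y]$, define
\begin{align*}
\mu^\omega(f)&=\iiint\omega(x)\,f\bigl((a_2,e^{i\vartheta},0)n_x^{-1}\bigr)\,da_2\,d\vartheta\,d\nu(x),\qquad\mu=\mu^1,\\
\mu^\vee(f)&=\iiint f\bigl((0,e^{i\vartheta},a_0)\bar n_y\bigr)\,da_0\,d\vartheta\,d\nu^\vee(y).
\end{align*}
The support of $\mu$ consists of all circles meeting $\supp\nu$, and that of $\mu^\vee$ consists of all circles meeting $\iota(\supp\nu^\vee)$. Both supports meet $\Omega^\circ$.

Let $\cD_i$ be the set of $c\in\Omega$ which are not $4^l$-resonant for any $l\ge i$, and let $\cD=\bigcup_i\cD_i$.

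\begin{theorem}\label{equi}
There is a function $\Phi:\cD\to[0,\infty)$, continuous on each $\cD_i$, such that for all $f\in C_c^\infty(\Omega^\circ)$,
\[
\lim_{N\to\infty}\cL_Nf(c)=\Phi(c)\,\mu^\vee(f)
\]
uniformly on each $\cD_i$. Moreover $\sup_N|\cL_Nf|\ll\la^{-3\e L4^i}$ on $\cD_i$.
\end{theorem}

\subsection{Estimates on average}

\begin{lemma}\label{sobolev}
Let $F=\cL_N^\omega f$ and let $\Omega'\subset\cC$ be compact. Uniformly in $N$, and for $h\in G$ near the identity,
\[
\|F\|_{L^2(\Omega')}\ll1,\qquad\|F(\cdot\,h)-F\|_{L^2(\Omega')}\ll\|h-1\|^{\kappa_0}.
\]
\end{lemma}

\begin{proof}
Extend $f$ to $V$ by $f(tc)=\chi_0(t)f(c)$, where $\chi_0$ is a bump function at $t=1$. Then $F(tc)=\chi_0(t)F(c)$. So it suffices to bound $\chi F$ in the Sobolev space $H^{\kappa_0}(V)$, for each $\chi\in C_c^\infty(V)$.

Let $f_w(v)=\chi(v)|\rho_w|^{-1}f(vw)$. If $vn_{x_w}=(a_2,a_1,a_0)$ and $\vartheta_w=\arg\rho_w$, then
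\begin{equation}\label{coords}
vw=\bigl(|\rho_w|a_2,\ e^{-i\vartheta_w}a_1,\ a_0/|\rho_w|\bigr)\bar n_{y_w}.
\end{equation}
So $f_w=|\rho_w|^{-1}H_w(a_2,a_1,a_0/|\rho_w|)$, where the functions $H_w$ form a bounded set in $C_c^\infty(V)$. Let $\ell_w\subset V^*$ be the line spanned by the functional $v\mapsto v(x_w)=a_0$. Then
\[
|\hat f_w(\xi)|\ll(1+\dist(\xi,\ell_w))^{-10}(1+|\rho_w||\xi|)^{-5}.
\]
The angle between $\ell_w$ and $\ell_{w'}$ is comparable to $|x_w-x_{w'}|$. Putting $r=|x_w-x_{w'}|+|\rho_w|$, we get
\[
|\hat f_w\hat f_{w'}|\ll(1+\dist(\xi,\ell_w))^{-5}(1+r|\xi|)^{-5},
\]
and hence
\[
\int|\hat f_w\hat f_{w'}|(1+|\xi|)^{2\kappa_0}\,d\xi\ll r^{-1-2\kappa_0}.
\]
The longest common prefix of $w$ and $w'$ has length $i$ with probability at most $\la^{si}$, and then $r\ge(\la/4)^{i+1}$. Therefore
\[
\|\chi F\|^2_{H^{\kappa_0}}\ll\sum_{i\ge0}\la^{si}\la^{-(1+\e)(1+2\kappa_0)i}.
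\]
The series converges because $1+2\kappa_0<s_0$ and $\e$ is small.
\end{proof}

\begin{lemma}\label{angle}
As $N\to\infty$, the law of $(x_w,y_w,\vartheta_w)$ for $w\in\cA^N$ tends to $\nu\otimes\nu^\vee\otimes d\vartheta$.
\end{lemma}

\begin{proof}
Fix an integer $l\ne0$, and put
\[
\Theta=2l\arg\frac{(1-yx)(1-y'x')}{(1-yx')(1-y'x)} .
\]
Fix $x\in\supp\nu$ and distinct $y,y'\in\supp\nu^\vee$. The points $x'\in D_{1/5}$ with $\Theta\in2\pi\Z$ lie on finitely many large circles. These are $\nu$-null, since $\cA$ is $1$-thin and $s>1$. So there are words $u,u',v,v'$ of some length $i$ with the following property: $\Theta$ stays away from $2\pi\Z$ whenever $y,y'$ come from words ending in $u,u'$, and $x,x'$ from words beginning with $v,v'$.

In $w=g_1\cdots g_N$ mark $\lfloor\sqrt N/2\rfloor$ windows of length $2i$, at distance at least $\sqrt N$ from each other and from the ends. Condition on all other letters. This determines $x_w$ and $y_w$ up to $o(1)$. We have $\vartheta_w=\sum_n\arg g_n'(x_{g_{n+1}\cdots g_N})$, and the dependence of the $n$-th term on $g_{n+d}$ decays exponentially in $d$. So, up to a uniform $o(1)$, the angle $\vartheta_w$ is a sum of independent terms $\vartheta'$, each depending on one window.

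By \eqref{rho}, the alternating sum of $l\vartheta'$ over the four values $uv,uv',u'v',u'v$ of its window is $-\Theta+o(1)$ modulo $2\pi$. Hence $|\E e^{il\vartheta'}|$ is bounded away from $1$. The conditional expectation of $e^{il\vartheta_w}$ therefore tends to $0$ uniformly.
\end{proof}

\begin{lemma}\label{weak}
For $f_1\in C_c(\cC)$, we have $\int f_1\,\cL_N^\omega f\,d\m_0\to\mu^\omega(f_1)\mu^\vee(f)$.
\end{lemma}

\begin{proof}
Use \eqref{coords} and replace $a_0$ by $|\rho_w|a_0$. Up to $o(1)$, uniformly in $w$, the quantity $|\rho_w|^{-1}\int f_1(c)f(cw)\,d\m_0(c)$ equals
\[
\iiint f_1\bigl((a_2,e^{i\vartheta},0)n_{x_w}^{-1}\bigr)\,f\bigl((0,e^{i(\vartheta-\vartheta_w)},a_0)\bar n_{y_w}\bigr)\,da_2\,da_0\,d\vartheta .
\]
Now apply Lemma \ref{angle}.
\end{proof}

\subsection{Proof of Theorem \ref{equi}}
For $\psi\in C_c^\infty(\operatorname{Lie}G)$ and small $r>0$, write
\[
F*\psi_r(c)=\int F(c\exp rX)\psi(X)\,dX .
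\]

\begin{lemma}\label{sup}
On $\Omega$ we have $|(\cL_N^\omega f)*\psi_r|\ll r^{-2\e}$, uniformly in $N$.
\end{lemma}

\begin{proof}
If $f(c'w)\ne0$, then $|c'(x_w)|\le C|\rho_w|$. So a word $w$ contributes at $c$ only if $x_w$ is within $O(r+|\rho_w|)$ of the circle $c$. In that case the relevant $X$ form a set of measure $O(|\rho_w|/(r+|\rho_w|))$, because translations normal to the circle change $c(x_w)$ at a rate comparable to $1$. Thus the term of $w$ is $O(1/(r+|\rho_w|))$.

Let $i\le N$ be maximal with $(\la/4)^i\ge r$. Then $r+|\rho_w|\ge(\la/4)^{i+1}$. The prefix of $w$ of length $i$ has $|\rho|\ge\max(r,|\rho_w|)$. So a contributing word has its prefix of length $i'=i-O(1)$ in $W_{i'}(c)$, and this has probability $O(\la^{(s-\beta)i})$. The total is $O(4^i\la^{-\e i})=O(r^{-2\e})$.
\end{proof}

Fix a smooth compactly supported probability density $\phi$ on $\operatorname{Lie}G$, and let $r_n=\la^{n/(32L^2)}$. For $n\le N$ and $u\in\cA^n$ put $F_u=\cL_{N-n}^{\omega}f$ with $\omega(x)=|1-y_ux|^2$. By \eqref{rho},
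\[
\cL_Nf(c)=\E_{u\in\cA^n}|\rho_u|^{-1}F_u(cu),
\]
and for $n<N$,
\[
|\rho_u|^{-1}F_u(c')=\E_{g\in\cA}|\rho_{ug}|^{-1}F_{ug}(c'g).
\]
For $c\in\Omega$ and large $n$, consider the smoothed quantity
\[
A_n=\E_{u\in\cA^n}|\rho_u|^{-1}(F_u*\phi_{r_n})(cu).
\]
Every circle in the support of $F_u$ meets $D_{1/3}$, so only $u\in W_n(c)$ contribute. Each has weight
\begin{equation}\label{weight}
\la^{sn}|\rho_u|^{-1}\le\la^{-2\e n}\la^{\beta n}.
\end{equation}
Lemma \ref{sup} and the smoothness of $f$ now give
\begin{equation}\label{ends}
|A_n|\ll\la^{-3\e n},\qquad|A_N-\cL_Nf(c)|\ll\la^{-2\e N}r_N\le\la^{\e N}.
\end{equation}

For $g\in\cA$ let $\psi^g$ be $\phi$ minus its push-forward under $(r_{n-1}/r_n)\operatorname{Ad}(g^{-1})$. This function has integral zero and does not depend on $n$. With $g$ the last letter of $u$, we have
\[
A_n-A_{n-1}=\E_{u\in\cA^n}|\rho_u|^{-1}(F_u*\psi^g_{r_n})(cu).
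\]
Write $r=r_n$. Let $\Psi$ be the maximum of the finitely many functions $|(\cL^\omega_{N-n}f)*\psi^g_r|$, where $g\in\cA$ and $\omega\in\{1,\operatorname{Re}x,\operatorname{Im}x,|x|^2\}$. By \eqref{weight},
\[
|A_n-A_{n-1}|\ll\la^{-2\e n}\int\Psi\,d\sigma_n^c .
\]

By Lemma \ref{sobolev}, $\Psi$ has $L^2$-norm $O(r^{\kappa_0})$ on a neighborhood of $\Omega$. It is $O(r^{-7})$-Lipschitz there, since the kernels have $C^1$-norm $O(r^{-7})$ on $G$. Let $E=\{c'\in\Omega:\Psi(c')>r^{\kappa_0/2}\}$. Then $\Psi\ge r^{\kappa_0/2}/2$ on the $r^8$-neighborhood of $E$, so this neighborhood has measure $O(r^{\kappa_0})$.

Suppose that $c\in\cD_i$ with $i$ large, and that $n\ge L4^i$. Choose $k=4^l$ with $l\ge i$ and $Lk\le n\le4Lk$, and let $j=\lceil k/L\rceil$. Then $\la^j\le r^8$ and $r\le\la^{k/(32L)}$. So $E$ is covered by $O(r^{\kappa_0}\la^{-3j})$ balls of radius $\la^j$, and this number is at most $\la^{-(3-\kappa)j}$. By Proposition \ref{flat} and Lemma \ref{sup},
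\[
|A_n-A_{n-1}|\ll\la^{-2\e n}\bigl(r^{\kappa_0/2}+\la^{\eta k}r^{-2\e}\bigr)\ll\la^{\e n}.
\]
The last step uses that $\e$ was chosen after $L$ and $\eta$. Summing, and using \eqref{ends}, we obtain
\begin{equation}\label{cauchy}
|\cL_Nf(c)-A_n|\ll\la^{\e n}\qquad(c\in\cD_i,\ L4^i\le n\le N).
\end{equation}
Together with \eqref{ends}, this gives the bound of the theorem for $N\ge L4^i$. For smaller $N$ the bound follows from \eqref{weight}.

Finally fix $n$ and let $N\to\infty$. The number $(F_u*\phi_{r_n})(cu)$ is the integral of $F_u$ against a non-negative function in $C_c(\cC)$ which depends continuously on $c$. By Lemmas \ref{sobolev} and \ref{weak}, $A_n\to\Phi_n(c)\mu^\vee(f)$ uniformly on $\Omega$, where $\Phi_n\ge0$ is continuous and independent of $f$. By \eqref{cauchy}, the functions $\Phi_n$ converge uniformly on each $\cD_i$, and their limit $\Phi$ has the required property. \qed

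\subsection{Some consequences}

\begin{corollary}\label{dominated}
Let $f,f_1\in C_c^\infty(\Omega^\circ)$. Let $\m$ be a $\G$-invariant measure without atoms, finite on a neighborhood of $\supp f_1$. Then $\m$-almost every point of $\supp f_1$ lies in only finitely many $R_{4^i}$, and
\[
\int f_1\,\cL_Nf\,d\m\to\mu^\vee(f)\int f_1\Phi\,d\m .
\]
In particular $\Phi\m_0=\mu$ on $\Omega^\circ$.
\end{corollary}

\begin{proof}
By Proposition \ref{islands}(2), $\m(R_k\cap\supp f_1)\ll\la^{\beta_0k/100}$, which gives the first claim. We have $\cD_{i+1}\setminus\cD_i\subset R_{4^i}$ and $12\e L<\beta_0/100$. So $\sup_N|\cL_Nf|$ is integrable on $\supp f_1$, and dominated convergence applies. For the last claim, compare with Lemma \ref{weak}.
\end{proof}

\begin{lemma}\label{sweep}
The $\G$-translates of $\supp\mu^\vee\cap\Omega^\circ$ are dense in $\cC_\Lambda$.
\end{lemma}

\begin{proof}
The repelling fixed point $\xi$ of a letter $g$ lies in $\iota(\supp\nu^\vee)$. If $c$ passes through $\xi$, then for large $n$ the circle $g^n(c)$ passes through $\xi$ and meets $D_{1/4}$. It therefore lies in $\supp\mu^\vee\cap\Omega^\circ$. So the translates include all circles meeting $\G\xi$, which is dense in $\Lambda$.
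\end{proof}

\section{Orbit closures and invariant measures}\label{sec:rigid}

\subsection{The set $\cO$}\label{setO}
Let $\cP=\{c\in\cD\cap\Omega^\circ:\Phi(c)>0\}$. By Corollary \ref{dominated}, $\m_0(\cP)>0$. If $c\g_n$ stays bounded for a sequence $\g_n\to\infty$, then $\g_no$ stays near the plane of $c$, and so $c\in\cC_\Lambda$. With Theorem \ref{equi} and Lemma \ref{sweep}, this shows that every point of $\cP$ has a dense orbit.

Choose $c_*\in\cP$ and $i_0$ such that $c_*\notin R_{4^i}$ for all $i\ge i_0$. For a large $i_1\ge i_0$ put $r_*=\la^{K4^{i_1}}$. Then $B(c_*,r_*)\subset\Omega^\circ$, and $\Phi\ge\Phi(c_*)/2$ on $B(c_*,r_*)\cap\cD_{i_0}$. Define
\[
\cO=B(c_*,r_*/2)\,\G .
\]

Given $U=B(c_*,r)$ with $r\le r_*/2$, put $E_{i_1}=U$. For $i>i_1$ let $E_i^+$ be the union of $E_{i-1}$ and the islands of level $4^i$ which meet it. Put
\[
E_i=E_i^+\setminus R_{4^i},\qquad E_\infty=\bigcap_i\overline{\bigcup_{l\ge i}E_l}.
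\]

\begin{lemma}\label{limit}
Every $E_i^+$ lies in $B(c_*,r+r_*/8)$, and $E_\infty\subset\cP\cap\cD_{i_0}$.
\end{lemma}

\begin{proof}
For $l>i\ge i_1$, every point of $E_l^+$ is within distance
\[
\sum_{l'>i}\la^{K4^{l'}/2}<\la^{K4^i}/8
\]
of $E_i$. The case $i=i_1$ is the first claim. Let $c\in E_\infty$ and $i\ge i_0$. Then $c$ is at distance less than $\la^{K4^i}$ from a point outside $R_{4^i}$. Indeed we can take a point of $E_i$ if $i>i_1$, and $c_*$ otherwise. So $c$ is not $4^i$-resonant. Thus $c\in\cD_{i_0}\cap B(c_*,r_*)\subset\cP$.
\end{proof}

\subsection{Proof of Theorem \ref{main}(1)}
Let $Z$ be a closed invariant set not containing $\cC_\Lambda$, and take $r=r_*/2$. Since $Z\cap\cP=\emptyset$, Lemma \ref{limit} and compactness give $l$ with $Z\cap E_l=\emptyset$. An orbit in $Z\cap\cO$ meets $E_{i_1}$. So for some $i\le l$ it meets $E_{i-1}$ but not $E_i$. By Proposition \ref{islands}(3) it meets $F_{4^i}$. Thus $Z\cap\cO$ consists of finitely many orbits, with non-elementary stabilizers. In particular it is countable. By the next lemma it has no accumulation point in $\cO$.

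\begin{lemma}
Let $Z\subset\cC$ be closed and invariant, and let $c$ be a non-isolated point of $Z$ with $\G_c$ non-elementary. Then every neighborhood of $c$ in $Z$ is uncountable.
\end{lemma}

\begin{proof}
Identify $c^\perp$ with the space of real binary quadratic forms, on which $G_c=\PSL_2(\R)$ acts by substitution. There are points $(1+o(1))c+v_n\in Z$ with $0\ne v_n\in c^\perp$, $v_n\to0$ and $v_n/\|v_n\|\to v_\infty$.

Choose a small closed interval $J\subset\mathbb P^1(\R)$, about a limit point of $\G_c$, on which $v_\infty$ does not vanish. Choose two hyperbolic elements of $\G_c$ with attracting points in the interior of $J$ and distinct repelling points outside $J$. Let $h_0,h_1$ be high powers of them. In coordinates in which $J$ is the positive quadrant, $h_0$ and $h_1$ are positive matrices. Their inverses map the closure $J'$ of the complement of $J$ to disjoint subintervals of $J'$.

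For $\omega\in\{0,1\}^{\mathbb N}$ let $h^{(l)}=h_{\omega_l}\cdots h_{\omega_1}$. By positivity, $\|v_nh^{(l)}\|\asymp\|v_n\|\,\|h^{(l)}\|$ for large $n$. Given a small $r>0$, we can therefore choose $l_n\to\infty$ with $\|v_nh^{(l_n)}\|\asymp r$. Any limit $v(\omega)$ of these vectors satisfies $c+v(\omega)\in Z$. It is a non-zero multiple of the square of a linear form whose kernel lies in $\bigcap_l(h^{(l)})^{-1}J'$. So the vectors $v(\omega)$ are distinct.
\end{proof}

Every $c\in\cO$ now has either a non-discrete orbit or an infinite stabilizer, so $\cO\subset\cC_\Lambda$. Since $c_*\in\cO$, the closure of $\cO$ is $\cC_\Lambda$. \qed

\subsection{Proof of Theorem \ref{measure}}
Let $U=B(c_*,r_*/4)$. By Theorem \ref{main}(1), the set $\cO\setminus U\G$ is a finite union of orbits. Let $\m$ be an invariant Radon measure on $\cO$ without atoms.

We first show that $\m$ is carried by $\cP\G$. By Lemma \ref{limit}, the sets $E_i^+$ attached to $U$ lie in a compact subset of $\cO$. By Proposition \ref{islands}(2),
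\[
\m(E_i)\ge(1-\la^{\beta4^i/100})\,\m(E_{i-1}).
\]
Hence $\m(\cP)\ge\m(E_\infty)\ge\m(U)/2$. Apply this to the restriction of $\m$ to $\cO\setminus\cP\G$. That restriction vanishes on $U\G$, and so it is zero.

Next let $f,f_1\in C_c^\infty(\cO\cap\Omega^\circ)$. By invariance,
\[
\int f_1\,\cL_Nf\,d\m=\int f(c)\,\E_{w\in\cA^N}|\rho_w|^{-1}f_1(cw^{-1})\,d\m(c).
\]
After conjugation by $\iota$, the average on the right is the operator $\cL_N$ of the dual system, for which $\mu$ and $\mu^\vee$ exchange roles. Let $\Phi^\vee$ be the corresponding function. Corollary \ref{dominated}, applied to both sides, gives
\[
\mu^\vee(f)\int f_1\Phi\,d\m=\mu(f_1)\int f\Phi^\vee\,d\m .
\]
By Lemma \ref{sweep} we can fix $f$ with $\mu^\vee(f)=1$. Then $\Phi\m=t\mu=t\Phi\m_0$ on $\cO\cap\Omega^\circ$, for some constant $t$. So $\m=t\m_0$ on $\cP$, and by invariance on $\cP\G$. This set carries both $\m$ and $\m_0|_\cO$, which proves the first assertion.

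The orbit of an atom of an invariant Radon measure cannot accumulate in $\cO$, so it is periodic. The second assertion follows. \qed

\subsection{Proof of Theorem \ref{periodic}(1)}
Since $\cO\setminus U\G$ is a finite union of orbits, there is $0\le f_0\in C_c(\cO)$ with $\{f_0>0\}\G=\cO$. Let $\m_i$ be the counting measure of $c_i\G$, scaled so that $\m_i(f_0)=\m_0(f_0)$. By invariance these measures are uniformly bounded on each compact subset of $\cO$. By Theorem \ref{measure} it is enough to show that a subsequential limit $\m$ has no atom.

An atom $c$ would be periodic. Given $M$, let $\cT\subset\G_c$ consist of high powers of $M$ hyperbolic elements with $2M$ distinct fixed points. A non-zero binary quadratic form has at most two zeros. So for $c'\ne c$ near $c$, all but at most two $h\in\cT$ satisfy $\|c'h-c\|>\|c'-c\|$, and the same is true for the inverses.

Let $B_0=B(c,r)\setminus\{c\}$ with $r$ small, and let $B_1=\bigcup_{h\in\cT}B_0h$. Sort the pairs $(c',h)\in B_0\times\cT$ according to whether $h$ moves $c'$ away from $c$. This gives
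\[
M\m_i(B_0)\le2\m_i(B_0)+2\m_i(B_1).
\]
The right side is bounded independently of $M$ and $i$, and $\m_i(\{c\})=0$ for large $i$. Hence $\m(\{c\})=O(1/M)$ for every $M$. \qed

\section{Orbital counting}\label{sec:count}

\begin{proposition}\label{lower}
Let $0<t<\delta-1$, and let $B\subset\cC$ be an open set meeting $\cC_\Lambda$. There is an open set $U$ meeting $\cC_\Lambda$ such that every $c\in U\G$ satisfies $\dim_{\rm H}(c\cap\Lambda_{\rm r})\ge t$, and $N_T(c,B)\gg_cT^t$ for all large $T$.
\end{proposition}

\subsection{Setup}
Run the constructions of Sections \ref{sec:res}--\ref{setO} again, with $s_0$ and $\theta$ chosen so that
\begin{equation}\label{choice}
40\theta+(1+\theta)t<(1-\theta)\beta_0 .
\end{equation}
The orbit of $c_*$ is dense, so for large $i_1$ some translate of $B(c_*,r_*)$ lies in $B$. Let $U=B(c_*,r_*/2)$. It suffices to treat $c\in U$ and $B=B(c_*,r_*)$.

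Write $|g|=d(o,go)$ and $\ell_k=k\log(1/\la)$. Call a finite set $S\subset\G$ a \emph{step of order $k$} if:
\begin{itemize}
\item $\#S\ge e^{(1-\theta)\beta\ell_k}$, and $|h|\le(1+\theta)\ell_k$ for all $h\in S$;
\item for every $g\in G$, at least half of the $h\in S$ satisfy
\begin{equation}\label{forward}
|gh|\ge|g|+(1-10\theta)\ell_k .
\end{equation}
\end{itemize}

\begin{lemma}\label{step}
Fix $\g_0\in\G$, and let $k$ be large. Let $S\subset W_k(B')$, where $B'\subset\Omega$ has diameter at most $\la^{3k/2}$, and suppose that $\#S\ge\la^{-(1-\theta)\beta k}$. Then $S\g_0$ is a step of order $k$. If $S$ is a resonant set, then $S$ and $S^{-1}$ are both steps.
\end{lemma}

\begin{proof}
By \eqref{size}, $|w\g_0|$ differs from $\ell_k$ by at most $\e\ell_k+O(1)\le\theta\ell_k$. If $h=w\g_0$ violates \eqref{forward}, then the Gromov product of $g^{-1}o$ and $wo$ at $o$ is at least $4\theta\ell_k$. The point $wo$ is at bounded distance from $(x_w,|\rho_w|)$. So two such words satisfy $|x_w-x_{w'}|\le C\la^{4\theta k}$. By \eqref{sep} they share a prefix of length $\lceil2\theta k\rceil$. By Lemma \ref{count} there are at most $2\la^{-(1-2\theta)\beta k}\le\#S/2$ of them.

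For $S^{-1}$, use the dual system, the set $cS\iota$ and the identity $w^{-1}=\iota w^\vee\iota$.
\end{proof}

By Lemma \ref{sweep} there are $0\le f\in C_c^\infty(\Omega^\circ)$ and $\g_0\in\G$ with $\mu^\vee(f)=1$ and $(\supp f)\g_0\subset U$. Fix a large $N$. By Theorem \ref{equi} and Lemma \ref{limit}, $\cL_Nf>\Phi(c_*)/4$ on $E_\infty$. By continuity the same holds on $E_{i_2}$ for some $i_2>i_1$. So each $c'\in E_{i_2}$ has $\gg\la^{-(\beta-2\e)N}$ words $w\in\cA^N$ with $c'w\in\supp f$. As $2\e<\theta\beta$, Lemma \ref{step} shows that the corresponding elements $w\g_0$ form a step $S(c')$ of order $N$, with $c'S(c')\subset U$.

\subsection{Proof of Proposition \ref{lower}}
Fix $c\in U$. We build a random path in $\G$, starting at the identity. To \emph{use} a step $S$ at the position $g$ means to move to $gh$, where $h$ is chosen uniformly among the elements of $S$ satisfying \eqref{forward}. Begin with $i=i_1+1$, and apply the following rules, under which $cg\in E_i^+$.
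\begin{enumerate}
\item If $cg\in R_{4^i}$, take the resonant set $S$ given by Proposition \ref{islands}(1). Use $S$ and then $S^{-1}$. The new circle $cg$ lies in the same island.
\item If $cg\in E_i$ and $i<i_2$, increase $i$ by one.
\item If $cg\in E_i$ and $i=i_2$, use $S(cg)$. The new circle lies in $U$, and we reset $i=i_1+1$.
\end{enumerate}
The path is infinite, and its steps have bounded length. The distance $|g|$ increases by at least $1$ at each step. Among any two consecutive positions, one satisfies $cg\in B$.

Let $p(g)$ be the probability that the path visits $g$. We claim that
\begin{equation}\label{visit}
p(g)\le e^{-t|g|}.
\end{equation}
Suppose that $g$ is reached from $g'$ by a step of order $k$. Then
\[
d(g'o,go)\le(1+\theta)\ell_k\qquad\text{and}\qquad|g'|\le|g|-(1-10\theta)\ell_k .
\]
By the thinness of triangles, $g'o$ lies within $20\theta\ell_k+C$ of a point of $[o,go]$ determined by $g$ and $k$. By discreteness there are $O_\G(e^{40\theta\ell_k})$ such $g'$. Each transition has conditional probability at most $2e^{-(1-\theta)\beta_0\ell_k}$. Induction on $|g|$ gives
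\[
p(g)\le e^{-t|g|}\cdot O_\G\Bigl(\sum_{k\ge\min(4^{i_1},N)}e^{(40\theta+(1+\theta)t-(1-\theta)\beta_0)\ell_k}\Bigr).
\]
By \eqref{choice} the last factor is at most $1$ when $i_1$ and $N$ are large. This proves \eqref{visit}.

For every $R>0$, the path visits some $g$ with $cg\in B$ and $R\le|g|\le R+O(1)$. By \eqref{visit} there are at least $e^{tR}$ such elements. This is the counting bound.

The image of the path in $\bH^3$ is a quasi-geodesic ray with uniform constants, and it stays near the plane of $c$. So it converges to a point of $c\cap\Lambda_{\rm r}$. If this point lies in a given spherical ball of radius $e^{-R}$, then the path visits one of $O(1)$ given elements with $|g|\ge R$. By \eqref{visit} this has probability $O(e^{-tR})$. The mass distribution principle gives $\dim_{\rm H}(c\cap\Lambda_{\rm r})\ge t$. \qed

\subsection{Proof of the remaining statements}

\begin{proof}[Proof of Theorem \ref{main}(2)]
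A non-periodic orbit in $\cO$ is dense. So it meets the set $U$ of Proposition \ref{lower} for every $t<\delta-1$ and every $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{periodic}(2)]
Apply Proposition \ref{lower} to a set $B$ which is relatively compact in $\cO$. By Theorem \ref{main}(1), applied to the complement of $U\G$, we have $c_i\in U\G$ for large $i$. Since $c_i\G\cap B$ is finite, $N_T(c_i,B)$ counts elements in finitely many cosets of $\G_{c_i}$. Hence $\delta(\G_{c_i})\ge t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{thin}]
A multiple of a rational vector has a discrete orbit, so it is periodic if it lies in $\cO$. Conversely, if $\G_c$ is non-elementary, its space of fixed vectors is $\R c$, so this line is rational.

Choose a null vector $\xi$ representing a limit point, with $\langle\xi,v\rangle\ne0$, and choose $c'\in\cC\cap\xi^\perp$. Then $c'+\R\xi\subset\cC_\Lambda$. So $B=\{c''\in\cC:\langle c'',v\rangle\in I\}$ meets $\cC_\Lambda$. Apply Theorem \ref{main}(2), using $\|\g^{-1}\|=\|\g\|$.
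\end{proof}

\begin{proof}[Proof of Corollary \ref{normal}]
Let $\G_0$ be the lattice. A non-trivial normal subgroup of a non-elementary Kleinian group of divergence type has critical exponent strictly greater than half that of the group \cite{Ja}. Hence $\delta>1$. Also $\cC_\Lambda=\cC$. By normality, Theorems \ref{main} and \ref{measure} hold on each of the open dense sets $\cO\g_0$, $\g_0\in\G_0$. Any two of these sets intersect, so the constants given by Theorem \ref{measure} agree. By Theorem \ref{lattice}, the complement of their union is countable.
\end{proof}

\end{document}
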